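\documentclass{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\bnd}{\partial}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\bd}{bd}
\renewcommand{\emptyset}{\varnothing}

\title{Almost linear space in minor-free digraphs:\\ exact distance oracles with logarithmic query time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Karczmarz and Zheng [SODA '25] showed that real-weighted $K_h$-minor-free digraphs have exact distance oracles with $O(\log n)$ query time and $O(n^{2-1/(4h-1)})$ space. We strengthen this result as follows.
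\begin{itemize}
\item For every fixed $h$ and $\eps>0$, we reduce the space to $O(n^{1+\eps})$ and keep the $O(\log n)$ query time. The oracle is deterministic and can be built in polynomial time.
\item More generally, for every integer $m\ge1$ we obtain $O(m^2n^{1+1/m})$ space and $2^{O(m)}\log n$ query time. This gives $n^{1+o(1)}$ space with $\log^{1+o(1)}n$ query time, and $n\log^{2+o(1)}n$ space with $n^{o(1)}$ query time.
\item The result is new even for planar digraphs, where the best query time known for $n^{1+o(1)}$ space was $\log^{2+o(1)}n$.
\end{itemize}
The main tool is a data structure that decides on which side of a curve made of shortest paths a vertex lies. It counts crossings modulo two and makes no distance queries, which lets it work on any surface and in the presence of vortices.
\end{abstract}

\section{Introduction}

An \emph{exact distance oracle} for a weighted digraph $G$ on $n$ vertices is a data structure that returns $d_G(s,t)$ for any given pair of vertices. A table of all answers is fast but has quadratic size. A sparse graph is a small representation of its own distances, but each query then requires a search. The basic question is which graph classes allow space close to that of the graph together with query time close to that of the table.

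\paragraph{Planar digraphs.}
For planar digraphs the question has been answered up to subpolynomial factors. Building on Cabello's use of Voronoi diagrams~\cite{Cab19}, Cohen-Addad, Dahlgaard and Wulff-Nilsen~\cite{CDW17} obtained $O(\log n)$ query time with $O(n^{5/3})$ space. The space was reduced to $O(n^{3/2})$ in~\cite{GMWW18}. Further work~\cite{CGMW19,LP21}, collected in~\cite{CGL23}, led to three tradeoffs: space $n^{4/3+o(1)}$ with query time $\log^{1+o(1)}n$, space $n^{1+o(1)}$ with query time $\log^{2+o(1)}n$, and space $n\log^{2+o(1)}n$ with query time $n^{o(1)}$. Mozes and Prigan~\cite{MP26} recently showed how to build the last two in $n^{1+o(1)}$ time.

\paragraph{$K_h$-minor-free digraphs and VC set systems.}
Much less is known when only a minor is excluded. Separators give $O(n^2/\sqrt r)$ space for query time $O(\sqrt r)$~\cite{Dji96}. Logarithmic query time with subquadratic space was achieved through set systems of bounded VC dimension, by Le and Wulff-Nilsen~\cite{LW24} for unweighted digraphs and by Karczmarz and Zheng~\cite{KZ25} for real weights. The latter oracle uses $O(n^{2-1/(4h-1)})$ space. This approach has since produced further subquadratic algorithms~\cite{CCG25}, including one for the real-weighted diameter~\cite{Zhe26}.

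Since the VC dimension grows with $h$, the exponents obtained in this way tend to $2$. For the unweighted diameter, Kluk et al.~\cite{KPPS25} obtained an exponent independent of the genus, but their method does not cover all minor-free graphs. To our knowledge, no exact oracle for $K_h$-minor-free digraphs was known with polylogarithmic query time and $O(n^{2-c})$ space for an absolute constant $c>0$.

\subsection{An algorithmic template}

We first describe the oracle for a triangulated planar digraph, and indicate which parts come from earlier work.

\paragraph{Pieces and lifting.}
Partition the faces recursively into pieces with small boundaries, using $O(m)$ levels. To answer a query $(s,t)$, we move $s$ along the shortest path to the boundaries of larger and larger pieces, as in~\cite{CGMW19}. We do the same with $t$, until the remaining distance can be read from a table. In one step we hold a vertex $u$ in a piece $P$, and we want the last boundary vertex of $P$ on the shortest path from $u$ to $t$.

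\paragraph{Point location.}
This is a point location problem in a Voronoi diagram. It can be solved by a binary search over a tree in the dual graph~\cite{GMWW18}. Each step of the search asks on which side of a curve $t$ lies, where the curve is made of $O(1)$ shortest paths. Long and Pettie~\cite{LP21} showed that these steps need no recursive distance queries, and that it suffices to end the search with two candidates and pursue both. Their side test relies on multiple-source shortest paths and on a further search among non-crossing subpaths.

\paragraph{Side tests by parity.}
We replace this test by a count of crossings with a dual path from a fixed face to $t$. Such counts are a classical device in planar graphs; see, e.g.,~\cite{PP93}. Our dual path descends through the pieces that contain $t$. The part of a shortest path inside a piece is determined by its first and last vertex in that piece. (Long and Pettie also store such pairs.) A piece with $r$ faces and $O(\sqrt r)$ boundary vertices therefore sees only $O(r)$ different paths passing through it. For each of them and each child piece, we store one parity bit and one pointer. A side test then follows $O(m)$ pointers.

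\subsection{Our contribution}

\paragraph*{A weighted distance oracle of almost linear size.}
Our main result is the following. Hidden constants depend only on $h$.

\begin{theorem}\label{thm:main}
Fix $h$. Let $G$ be a real-weighted $K_h$-minor-free digraph with $n\ge2$ vertices and no negative cycle, and let $m\ge1$ be an integer. Then $G$ has a deterministic exact distance oracle with $O(m^2n^{1+1/m})$ space and $2^{O(m)}\log n$ worst-case query time. The oracle can be constructed in polynomial time.
\end{theorem}

Taking $m=\lceil1/\eps\rceil$, $m\approx\sqrt{\log\log n}$, and $m\approx\log n/\log\log\log n$ gives three consequences.

\begin{corollary}\label{cor:main}
Such a digraph has exact distance oracles with
\begin{enumerate}[label=(\arabic*),nosep]
\item $O(n^{1+\eps})$ space and $O(\log n)$ query time, for every fixed $\eps>0$;
\item $n^{1+o(1)}$ space and $\log^{1+o(1)}n$ query time;
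\item $n\log^{2+o(1)}n$ space and $n^{o(1)}$ query time.
\end{enumerate}
\end{corollary}

Part (1) keeps the query time of~\cite[Theorem~1.1]{KZ25} and lowers the space exponent from $2-1/(4h-1)$ to $1+\eps$. The exponent cannot go below $1$, since the distances in a weighted path determine all its weights.

\paragraph*{Faster queries in planar digraphs.}
Part (2) improves the query time of~\cite{LP21,CGL23} for space $n^{1+o(1)}$ by a factor of $\log^{1-o(1)}n$. Part (3) matches the other end of their tradeoff, now for every excluded minor. We do not match the construction time of~\cite{MP26}.

\paragraph*{Handling vortices.}
We use the graph minor structure theorem, in which the main difficulty for distances comes from vortices. We project each vortex onto a path in the surface, so that crossings can still be counted. We then cut this path into few segments, each of which meets $O(1)$ Voronoi cells. The number of segments is bounded using the sparsity of minor-free graphs.

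\subsection{Organization}
Section~\ref{sec:models} introduces surface models, the objects on which the oracle works. Section~\ref{sec:side} gives the side test, and Section~\ref{sec:locators} reduces point location to side tests. Section~\ref{sec:oracle} assembles the oracle for surface models. Section~\ref{sec:reduction} deduces Theorem~\ref{thm:main}. The hierarchy of pieces is constructed in Appendix~\ref{app:hierarchy}.

\subsection{Preliminaries}
A digraph is $K_h$-minor-free if its underlying undirected graph is. A memory word holds a real number or an $O(\log n)$-bit integer. Queries only add and compare reals. All digraphs have no negative cycles, and the distance to an unreachable vertex is $\infty$.

In a given digraph, number the arcs and give the $i$-th arc the secondary weight $2^i$. If $v$ is reachable from $u$, let $\pi(u,v)$ be the shortest $u\to v$ path of least secondary weight. This path is unique and simple, and \emph{every subpath of such a path is again of the form $\pi(x,y)$}. Secondary weights are used only in preprocessing.

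\section{Surface models}\label{sec:models}

A \emph{triangulation} $M$ is a connected loopless multigraph, cellularly embedded in a closed surface (orientable or not), such that every face has three sides and every edge has different faces on its two sides. The dual $M^*$ is connected and cubic. We identify its nodes with the faces of $M$ and its edges with the edges of $M$.

For a set $F$ of faces, $\bd(F)$ is the set of edges with exactly one side in $F$. Every vertex of $M$ has even degree in $\bd(F)$. The \emph{sum} of edge sets is their symmetric difference.

\begin{definition}\label{def:model}
A \emph{$(k,\delta)$-surface model} of a digraph $H$ consists of a triangulation $M$, vertex-disjoint paths in $M$ called \emph{rims}, and a map $\phi:V(H)\to V(M)$. The map also assigns to each arc $uv$ with $\phi(u)\ne\phi(v)$ an edge $\phi(uv)$ of $M$ joining $\phi(u)$ and $\phi(v)$. We require the following.
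\begin{enumerate}[label=(M\arabic*)]
\item $M$ has Euler genus at most $k$, and there are at most $k$ rims.
\item A vertex of $M$ has at most $k$ preimages if it lies on a rim, and at most one otherwise.
\item Let $H^+$ be obtained from the underlying graph of $H$ by adding a disjoint copy of every rim and joining the copy of each rim vertex $z$ to all vertices of $\phi^{-1}(z)$. Every simple minor of $H^+$ has at most $\delta$ times as many edges as vertices.
\end{enumerate}
\end{definition}

Here $k$ and $\delta$ are positive integer constants. A planar digraph has a model without rims, in which $\phi$ is the inclusion into a triangulation of the sphere. In general there will be one rim per vortex. A model of $H$ is also a model of the reverse of $H$.

The bulk of the paper proves the following.

\begin{theorem}\label{thm:model}
Let $H$ be a real-weighted digraph, given with a $(k,\delta)$-surface model that has $N$ faces. For every integer $m\ge1$, one can construct in polynomial time an exact distance oracle for $H$ with $O(m^2N^{1+1/m})$ space and $2^{O(m)}\log N$ query time. Hidden constants depend only on $k$ and $\delta$.
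\end{theorem}

Until the end of Section~\ref{sec:oracle}, we fix $H$ and its model, and write $d$ for $d_H$. Note that $|V(H)|=O(N)$. We also fix a spanning tree $\tau$ of $M$ that contains all rims. The \emph{projection} $\overline{\pi}$ of a path $\pi$ in $H$ is the sum of the sets $\{\phi(uv)\}$ over its arcs $uv$ with $\phi(u)\neq\phi(v)$.

\begin{definition}
An \emph{elementary chain} is a projection $\overline{\pi(x,y)}$, the edge set of a path in $\tau$, or a single edge of $M$. A set $F$ of faces is \emph{testable} if $\bd(F)$ is a sum of at most $14(k+1)$ elementary chains.
\end{definition}

\section{Side tests in a hierarchy of pieces}\label{sec:side}

In this section we show how to store many testable sets so that membership can be decided quickly. A \emph{piece} is a nonempty set $P$ of faces that induces a connected subgraph of $M^*$. Write $b(P)=|\bd(P)|$. We use the following hierarchy, whose construction is deferred to Appendix~\ref{app:hierarchy}.

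\begin{lemma}\label{lem:hierarchy}
Let $\kappa\ge1$ be an integer, $\rho=16^\kappa$, and $L=\lceil(\log_{3/2}N)/\kappa\rceil$. In polynomial time one can find partitions $\cP_0,\dots,\cP_L$ of the faces into pieces such that:
\begin{enumerate}[label=(\arabic*),nosep]
\item $\cP_0$ consists of single faces, and $\cP_L$ is the only partition with just one piece, called the root;
\item for $i\ge1$, each piece of $\cP_i$ is a union of at most $\rho$ pieces of $\cP_{i-1}$, called its children;
\item $\sum_{P\in\cP_i}b(P)^2=O(N)$ for every $i$.
\end{enumerate}
\end{lemma}

We call $i$ the \emph{level} of a piece of $\cP_i$, and regard pieces of different levels as different. Each piece stores a pointer to its parent and its position among its siblings. Thus the pieces containing a given face can be listed in $O(L)$ time.

Let $V(P)$ be the set of vertices $v$ of $H$ such that $\phi(v)$ is incident with a face of $P$. Let $\bnd P$ consist of those $v\in V(P)$ for which $\phi(v)$ is also incident with a face outside $P$. The other vertices of $V(P)$ are \emph{interior} to $P$.

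\begin{observation}\label{obs:boundary}
(a) $|\bnd P|\le2k\,b(P)$. (b) If an arc, in either direction, joins $v\in V(P)$ and $v'\notin V(P)$, then $v\in\bnd P$. (c) A vertex is interior to at most one piece of each level, and to no piece of level $0$.
\end{observation}
\begin{proof}
A vertex of $M$ incident with faces both in and outside $P$ is an endpoint of an edge of $\bd(P)$, which gives (a). In (b), the arc is mapped to an edge of $M$. The faces of this edge are incident with $\phi(v')$, so they lie outside $P$, and they are also incident with $\phi(v)$. For (c), a piece contains all faces around each of its interior vertices, and there are at least two such faces.
\end{proof}

Let $E(P)$ be the set of edges of $M$ with both sides in $P$. The \emph{restriction} of an edge set $A$ to $P$ is $A|_P=A\cap E(P)$. The next lemma is the key to the space bound.

\begin{lemma}\label{lem:restrictions}
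Let $\cA$ be a family of $q$ elementary chains. For every level $i$,
\[
\sum_{P\in\cP_i}\bigl|\{A|_P:A\in\cA\}\setminus\{\emptyset\}\bigr|=O(N+q).
\]
\end{lemma}
\begin{proof}
First consider a projection $A=\overline{\pi}$ with $A|_P\ne\emptyset$. Let $x$ and $y$ be the first and the last vertex of $\pi$ in $V(P)$. An arc that is mapped into $E(P)$ has both ends in $V(P)$, so all such arcs of $\pi$ lie between $x$ and $y$. That subpath is $\pi(x,y)$, and hence
\[
A|_P=\overline{\pi(x,y)}\big|_P .
\]
If neither endpoint of $\pi$ is interior to $P$, then $x,y\in\bnd P$ by Observation~\ref{obs:boundary}(b). There are at most $|\bnd P|^2=O(b(P)^2)$ restrictions of this kind, and these numbers sum to $O(N)$ over the level. On the other hand, at most two pieces of the level have an endpoint of $\pi$ as an interior vertex. Such pieces contribute at most $2q$ further restrictions in total.

Paths in $\tau$ are also determined by their endpoints and closed under taking subpaths. So the same argument applies to them, with vertices of $M$ in place of vertices of $H$. Finally, a single edge belongs to $E(P)$ for at most one piece of the level.
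\end{proof}

\begin{lemma}[Side tests]\label{lem:side}
Suppose $q$ testable sets are given, each with its list of elementary chains. One can build in polynomial time a data structure of size $O(L\rho(N+q))$ that, given a pointer to one of the sets $F$ and a face $f$, decides whether $f\in F$ in $O(L)$ time.
\end{lemma}
\begin{proof}
Choose a base face $f_P$ in every piece $P$, and let $f_*$ be the base face of the root. For each child $P'$ of $P$, choose a path in $M^*[P]$ from $f_P$ to $f_{P'}$, and let $\gamma_{P'}\subseteq E(P)$ be its edge set.

Let $\{f\}=P_0\subseteq\dots\subseteq P_L$ be the pieces containing $f$. The paths chosen for $P_{L-1},\dots,P_0$ concatenate to a dual walk from $f_*$ to $f$. This walk enters or leaves $F$ exactly when it uses an edge of $\bd(F)$. If $\bd(F)$ is the sum of the elementary chains $A_1,\dots,A_c$, we get
\begin{equation}\label{eq:parity}
[f\in F]\equiv[f_*\in F]+\sum_{j=1}^{c}\sum_{i=1}^{L}\bigl|A_j|_{P_i}\cap\gamma_{P_{i-1}}\bigr|\pmod2 .
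\end{equation}
Here we used $\gamma_{P_{i-1}}\subseteq E(P_i)$.

Let $\cA$ be the family of all $O(q)$ given chains. For every piece $P$ of positive level and every \emph{distinct} nonempty set $B\in\{A|_P:A\in\cA\}$, we create one \emph{record}. It is an array that holds, for each child $P'$ of $P$,
\begin{itemize}[nosep]
\item the bit $|B\cap\gamma_{P'}|\bmod2$, and
\item a pointer to the record of $(P',B|_{P'})$, or a null pointer if $B|_{P'}=\emptyset$.
\end{itemize}
The required record exists because $(A|_P)|_{P'}=A|_{P'}$, and because $E(P')=\emptyset$ at level $0$. The sets $B$ and $\gamma_{P'}$ themselves are not stored. By Lemma~\ref{lem:restrictions} there are $O(L(N+q))$ records, each of size $O(\rho)$.

With each set $F$ we store the bit $[f_*\in F]$ and pointers to the records of its nonempty chains at the root. To evaluate an inner sum in~\eqref{eq:parity}, we follow the pointers along $P_L,P_{L-1},\dots$ and add up the bits, stopping at a null pointer. This takes $O(L)$ time for each of the $c=O(1)$ chains.
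\end{proof}

\section{Point location by side tests}\label{sec:locators}

For each vertex $v$ of $H$, fix a face $f(v)$ incident with $\phi(v)$.

\begin{definition}
Let $u\in V(H)$ and $X\subseteq V(H)$. A \emph{locator} for $(u,X)$ is a binary decision tree whose input is a face. Each internal node asks whether the face belongs to a testable set, and each leaf lists $O(1)$ vertices of $X$. Whenever $\pi(u,v)$ exists and meets $X$, the leaf reached by $f(v)$ must list the last vertex of $X$ on $\pi(u,v)$.
\end{definition}

\begin{lemma}\label{lem:locator}
For all $u$ and $X$, a locator with $O(|X|+1)$ nodes and depth $O(\log N)$ can be computed in polynomial time, together with the elementary chains of its tests.
\end{lemma}

The rest of this section proves the lemma. Put $\xi=|X|+1$. The paths $\pi(u,\cdot)$ form a tree on the vertices reachable from $u$. The \emph{owner} of such a vertex $v$ is the last vertex of $X\cup\{u\}$ on $\pi(u,v)$. The vertices with a given owner form a \emph{cell}. There are at most $\xi$ cells, and they are disjoint subtrees.

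\paragraph{Cutting the rims.}
A subpath of a rim \emph{sees} a cell if one of its vertices has a preimage in that cell.

\begin{claim}\label{clm:segments}
The vertices of the rims can be partitioned into at most $\xi+k$ subpaths, called \emph{segments}, each of which sees fewer than $2\delta+k$ cells.
\end{claim}
\begin{proof}
Scan each rim, and end the current segment as soon as it sees at least $2\delta$ cells. Call such a segment \emph{full}. Each rim has at most one segment that is not full. A single vertex sees at most $k$ cells, so every segment sees fewer than $2\delta+k$.

Suppose there are $p$ full segments. In $H^+$, contract each cell and the copy of each full segment. This gives a simple minor with at most $p+\xi$ vertices and at least $2\delta p$ edges. By (M3), $2\delta p\le\delta(p+\xi)$, so $p\le\xi$.
\end{proof}

\paragraph{A colored spanning forest.}
Call a vertex of $M$ that is not on a rim \emph{live} if it has a preimage reachable from $u$, and \emph{dead} otherwise. Orient every rim, and root $\tau$ arbitrarily. We assign parent edges in $M$ as follows.
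\begin{itemize}[nosep]
\item A rim vertex other than the first on its rim takes the rim edge to its predecessor.
\item A live vertex $\phi(v)$ with $v\ne u$ takes the edge $\phi(v'v)$, where $v'v$ is the last arc of $\pi(u,v)$. This edge exists because $v$ is the only preimage of $\phi(v)$.
\item A dead vertex other than the root of $\tau$ takes its parent edge in $\tau$.
\end{itemize}
The parent of a rim vertex is a rim vertex, and the parent of a live vertex is live or on a rim. None of the three rules creates a cycle by itself. So the parent edges form a rooted spanning forest $\Phi$ of $M$, and it has at most $k+2$ roots.

Let $\Phi[x]$ be the edge set of the path from $x$ to its root. This path follows $\tau$ through dead vertices, then a shortest path backwards through live vertices, and then a rim. Any of the three parts may be empty. Since rims lie in $\tau$, \emph{$\Phi[x]$ is a sum of at most three elementary chains}.

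We now color the vertices of $M$, and attach to each color a list of $O(1)$ vertices of $H$.
\begin{itemize}[nosep]
\item Each segment gets a new color. Its list consists of the owners of the cells that it sees.
\item Each live vertex $\phi(v)$ with $v\in X\cup\{u\}$ gets a new color with list $\{v\}$.
\item A dead root gets a new color with an empty list.
\item Every other vertex inherits the color of its parent.
\end{itemize}
By Claim~\ref{clm:segments}, only $O(\xi)$ edges of $\Phi$ are \emph{bichromatic}, that is, have ends of different colors.

\begin{claim}\label{clm:lists}
If $v$ is reachable from $u$, then its owner is on the list of the color of $\phi(v)$.
\end{claim}
\begin{proof}
This holds by construction if $\phi(v)$ is on a rim or $v\in X\cup\{u\}$. Otherwise, let $v'$ precede $v$ on $\pi(u,v)$. Then $v$ and $v'$ have the same owner, and $\phi(v)$ and $\phi(v')$ have the same color. The claim follows by induction along the path.
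\end{proof}

\paragraph{A dual tree.}
We use a tree--cotree decomposition (cf.~\cite{Epp03}). Add at most $k+1$ edges to $\Phi$ to obtain a spanning tree $T$ of $M$. A nonempty set $\bd(F)$ has all degrees even, so it is not contained in $T$. Hence $M^*$ stays connected after the edges of $T$ are deleted. Let $C$ be a spanning tree of what remains.

By Euler's formula, the number of edges in neither $T$ nor $C$ equals the Euler genus of $M$. So the set $\Lambda$ of edges in neither $\Phi$ nor $C$ has size at most $2k+1$.

\begin{claim}\label{clm:testable}
Let $e$ be an edge of $C$, and let $F$ be the set of faces in one component of $C-e$. Then $F$ is testable.
\end{claim}
\begin{proof}
We have $\bd(F)\setminus\Phi\subseteq\Lambda\cup\{e\}$. We show that
\begin{equation}\label{eq:cycles}
\bd(F)=\sum_{xy\in\bd(F)\setminus\Phi}\bigl(\{xy\}+\Phi[x]+\Phi[y]\bigr).
\end{equation}
Let $Z$ be the sum of the two sides. Then $Z\subseteq\Phi$, and every vertex other than a root has even degree in $Z$. If $Z$ were nonempty, it would have two leaves in the same tree of $\Phi$, and at most one of them is a root. So $Z=\emptyset$. The right side of~\eqref{eq:cycles} has at most $2k+2$ terms, each a sum of at most seven elementary chains.
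\end{proof}

\begin{claim}\label{clm:regions}
One can delete $O(\xi)$ edges of $C$ so that, for each resulting component $U$, the vertices incident with faces of $U$ have at most three colors.
\end{claim}
\begin{proof}
Call a face \emph{special} if it is incident with an edge of $\Lambda$ or with a bichromatic edge of $\Phi$. There are $O(\xi)$ special faces. Let $C'$ be the smallest subtree of $C$ containing them. Let $Y$ consist of the special faces and the faces of degree three in $C'$, so that $|Y|=O(\xi)$. Delete all edges of $C$ incident with $Y$. Each face of $Y$ becomes a component, and it has only three vertices.

Let $U$ be any other component. At most two deleted edges leave $U$. Indeed, three such edges would lead to three faces of $Y$. The paths in $C$ between these faces would meet at a face of $U$ of degree three in $C'$, which is impossible.

Glue copies of the triangles of $U$ along the edges of the tree $C[U]$. The result is a triangulated polygon with all its corners on the boundary. This boundary maps to a closed walk in $M$ that visits every vertex incident with a face of $U$. At most two steps of the walk use deleted edges of $C$. Since no face of $U$ is special, every other step uses an edge of $\Phi$ that is not bichromatic. A closed walk that changes color at most twice has at most two colors.
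\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:locator}]
Contract the components given by Claim~\ref{clm:regions}. This turns $C$ into a tree with $O(\xi)$ nodes. Its maximum degree is at most three, by the proof of that claim. Every subtree with at least two nodes therefore has an edge that leaves at most $3/4$ of its nodes on each side.

Splitting recursively at such edges gives a decision tree with $O(\xi)$ nodes and depth $O(\log N)$ that identifies the component containing the input face. The test for an edge $e$ asks on which side of $e$ the face lies in $C$. This is membership in a testable set, by Claim~\ref{clm:testable}.

At the leaf of a component, we list the vertices of $X$ that appear on the lists of its at most three colors. If $\pi(u,v)$ meets $X$, then the last vertex of $X$ on it is the owner of $v$. By Claim~\ref{clm:lists}, this vertex is listed at the leaf reached by $f(v)$. All steps of the construction take polynomial time.
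\end{proof}

\section{Exact distance oracles in surface models}\label{sec:oracle}

We now prove Theorem~\ref{thm:model}. Apply Lemma~\ref{lem:hierarchy} with $\kappa=\lceil(\log_2N)/(6m)\rceil$. Then
\begin{equation}\label{eq:parameters}
L=O(m)\qquad\text{and}\qquad\rho^{3/2}=2^{6\kappa}\le64N^{1/m}.
\end{equation}

\paragraph*{Constructing the distance oracle.}
Store each set $\bnd P$ as a list. For a piece $P$ of positive level, let $S(P)$ be the concatenation of the lists $\bnd P'$ over its children $P'$. Each child stores the offset of its list in $S(P)$. The oracle has three parts.
\begin{enumerate}[label=(\arabic*)]
\item For every piece $P$ of positive level, a table of the distances $d(u,v)$ for $u,v\in S(P)$. These are distances in the whole of $H$.
\item For every non-root piece $P$ of positive level and every $u\in S(P)$, a locator for $(u,\bnd P)$. With each vertex $x$ listed at a leaf, we store $d(u,x)$ and the position of $x$ in $\bnd P$.
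\item One instance of Lemma~\ref{lem:side} for the tests of all these locators.
\end{enumerate}
We also build parts (2) and (3) for the reverse of $H$, using the same hierarchy. All of this takes polynomial time. A locator can be evaluated in $O(L\log N)$ time.

\paragraph*{Lifting an endpoint.}
The query algorithm uses the following procedure. The minimum of an empty set is $\infty$.

\begin{lemma}\label{lem:lift}
Let $s,t\in V(H)$, and let $P_0\subseteq\dots\subseteq P_L$ be the pieces containing $f(s)$. Suppose that $0\le i<L$ and that $t$ is interior to none of $P_1,\dots,P_i$. In $2^{O(L)}\log N$ time one can compute a list of $2^{O(L)}$ pairs $(u,\omega)$ with $u\in\bnd P_i$ such that
\[
d(s,t)=\min_{(u,\omega)}\bigl(\omega+d(u,t)\bigr).
\]
Each $u$ is returned with its position in $\bnd P_i$.
\end{lemma}
\begin{proof}
For $i=0$, take the single pair $(s,0)$. Here $s\in\bnd P_0$ by Observation~\ref{obs:boundary}(c), and this list has constant length.

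For $i\ge1$, start from the list for $i-1$. For each of its pairs $(u,\omega)$, evaluate the locator for $(u,\bnd P_i)$ on $f(t)$. Replace the pair by the pairs $(x,\omega+d(u,x))$, where $x$ ranges over the vertices at the leaf reached.

By the triangle inequality, the minimum does not decrease. To see that it does not increase, suppose $d(u,t)<\infty$. The path $\pi(u,t)$ starts in $V(P_i)$, and it ends in $\bnd P_i$ or outside $V(P_i)$. By Observation~\ref{obs:boundary}(b), it meets $\bnd P_i$. The locator lists the last vertex $x$ of $\bnd P_i$ on the path, and $d(u,x)+d(x,t)=d(u,t)$.

Each level multiplies the length of the list by $O(1)$. So we evaluate $2^{O(L)}$ locators in total.
\end{proof}

\paragraph*{Distance query.}
Given $s$ and $t$, let $P_i$ and $Q_i$ be the pieces of level $i$ containing $f(s)$ and $f(t)$. Let $j\ge1$ be smallest with $P_j=Q_j$.
\begin{enumerate}
\item Apply Lemma~\ref{lem:lift} to $(s,t)$ with $i=j-1$. This gives pairs $(u,\omega)$ with $u\in\bnd P_{j-1}$.
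\item For each such pair, apply Lemma~\ref{lem:lift} in the reverse digraph to $(t,u)$, again with $i=j-1$. This gives pairs $(v,\omega')$ with $v\in\bnd Q_{j-1}$ and $d(u,t)=\min_{(v,\omega')}(d(u,v)+\omega')$.
\item Return the minimum of $\omega+d(u,v)+\omega'$ over all combinations found, reading $d(u,v)$ from the table of $P_j$.
\end{enumerate}

\paragraph*{Correctness.}
Both $u$ and $v$ belong to $S(P_j)$, so the table contains $d(u,v)$. It remains to check the hypothesis of Lemma~\ref{lem:lift}, which is vacuous for $j=1$. For $j>1$, the pieces $P_{j-1}$ and $Q_{j-1}$ are disjoint. The vertex $\phi(t)$ is incident with a face of $Q_{j-1}$, so $t$ is interior to none of $P_1,\dots,P_{j-1}$. Likewise, $\phi(u)$ is incident with a face of $P_{j-1}$, so $u$ is interior to none of $Q_1,\dots,Q_{j-1}$.

\paragraph*{Query runtime.}
We apply Lemma~\ref{lem:lift} $2^{O(L)}$ times. By~\eqref{eq:parameters}, the total time is $2^{O(m)}\log N$.

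\paragraph*{Space analysis.}
Fix a level $i\ge1$. A piece has at most $\rho$ children, so Observation~\ref{obs:boundary}(a) and the Cauchy--Schwarz inequality give
\[
\sum_{P\in\cP_i}|S(P)|^2\le4k^2\rho\sum_{P'\in\cP_{i-1}}b(P')^2=O(\rho N).
\]
Thus the tables take $O(L\rho N)$ space over all levels.

A non-root piece has $b(P)\ge1$, so each of its locators has $O(b(P))$ nodes. The number of locator nodes at level $i$ is therefore at most a constant times
\[
\sum_{P\in\cP_i}|S(P)|\,b(P)\le\Bigl(\sum_{P\in\cP_i}|S(P)|^2\Bigr)^{1/2}\Bigl(\sum_{P\in\cP_i}b(P)^2\Bigr)^{1/2}=O(\sqrt\rho\,N).
\]
So there are $q=O(L\sqrt\rho\,N)$ tests in all. By Lemma~\ref{lem:side} they take $O(L^2\rho^{3/2}N)$ space, which dominates the other parts. By~\eqref{eq:parameters}, this is $O(m^2N^{1+1/m})$. Theorem~\ref{thm:model} follows.

\section{From surface models to minor-free digraphs}\label{sec:reduction}

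We first state the results that we need from graph minor theory. A graph is \emph{$k$-almost embeddable} if it is a union $J_0\cup J_1\cup\dots\cup J_p$ with $p\le k$ and the following properties.
\begin{itemize}[nosep]
\item $J_0$ is embedded in a surface of Euler genus at most $k$. The \emph{vortices} $J_1,\dots,J_p$ are pairwise vertex-disjoint.
\item There are disjoint closed discs $D_1,\dots,D_p$ in the surface. The disc $D_j$ meets the drawing of $J_0$ exactly in $V(J_0)\cap V(J_j)$, and these vertices $z_1,\dots,z_\ell$ lie on its boundary in this order.
\item The vortex $J_j$ has a path decomposition $(X_1,\dots,X_\ell)$ with $z_i\in X_i$ and $|X_i|\le k$.
\end{itemize}
In a tree decomposition, an \emph{adhesion set} is the intersection of two adjacent bags. The \emph{torso} of a bag is the subgraph it induces, with the adhesion sets of its incident tree edges made into cliques.

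\begin{theorem}[Robertson--Seymour~\cite{RS03}; algorithms in~\cite{DHK05,GKR13}]\label{thm:rs}
For every $h$ there is a $k$ with the following property. Every $K_h$-minor-free graph has a tree decomposition with adhesion sets of size at most $k$ in which every torso becomes $k$-almost embeddable after deleting at most $k$ vertices, called its \emph{apices}. For fixed $h$, the decomposition and the embeddings can be computed in polynomial time.
\end{theorem}

\begin{theorem}[Joret--Wood~\cite{JW13}, Mader~\cite{Mad67}]\label{thm:sparse}
For every $k$ there is a $\delta$ such that every simple minor of a $k$-almost embeddable graph has at most $\delta$ times as many edges as vertices.
\end{theorem}

Indeed, the order of a complete minor in such a graph is bounded in terms of $k$~\cite{JW13}, and excluding a complete minor bounds the edge density~\cite{Mad67}.

\subsection{Vortices}

We split each vortex vertex into one copy per bag and project the copies to the boundary of the disc. A similar projection is used in~\cite{JW13}.

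\begin{lemma}\label{lem:vortex}
Let $J$ be a weighted digraph with $\nu\ge1$ vertices whose underlying graph is $k$-almost embeddable. Given this structure, one can compute in polynomial time a digraph $H$, a $(k,\delta)$-surface model of $H$ with $O(\nu)$ faces, and a distance-preserving map $V(J)\to V(H)$. The constant $\delta$ depends only on $k$.
\end{lemma}
\begin{proof}
Consider a vortex with vertices $z_1,\dots,z_\ell$ on its disc and with bags $X_1,\dots,X_\ell$. Replace each vertex $v$ of the vortex by copies $(v,i)$, one for each bag $X_i$ containing it. Join consecutive copies by arcs of weight zero in both directions. Place each arc $uv$ of the vortex between $(u,i)$ and $(v,i)$, for one bag $X_i$ containing both ends. Let $(z_i,i)$ take the place of $z_i$ in $J_0$.

Doing this for all vortices gives $H$. All copies of a vertex are at distance zero from each other. So $H$ has no negative cycle, and mapping each vertex to any of its copies preserves distances.

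Draw the path $z_1z_2\cdots z_\ell$ along the boundary of each disc. These paths are the rims. Extend the drawing of $J_0$ and the rims to a triangulation $M$ in the standard way. First add $O(\nu+k)$ edges, subdivided to avoid loops, so that the drawing is connected, cellular and has an edge. Then put a new vertex in every face and join it to all corners of that face. The result has $O(\nu)$ faces.

Set $\phi(v,i)=z_i$, and let $\phi$ be the identity on the other vertices. Map the arcs of $J_0$ to their own edges, and map the arcs between consecutive copies to rim edges. Every other arc has both ends mapped to the same vertex. Conditions (M1) and (M2) hold.

For (M3), let $z_i^+$ be the copy of the rim vertex $z_i$ in $H^+$. Put $Y_i=\phi^{-1}(z_i)\cup\{z_i^+\}$ and $Y_{\ell+1}=\emptyset$. The sets $Y_i\cup Y_{i+1}$, for $i=1,\dots,\ell$, form a path decomposition of the split vortex together with the copied rim and its edges. The $i$-th of these bags contains $(z_i,i)$ and has at most $2k+2$ vertices. Hence $H^+$ is $(2k+2)$-almost embeddable, and Theorem~\ref{thm:sparse} gives (M3).
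\end{proof}

\subsection{Apices and the tree decomposition}

The remaining steps are routine.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the decomposition of Theorem~\ref{thm:rs}, with tree $\mathcal T$ and bags $W_x$. Whenever a bag is contained in an adjacent bag, contract it into that bag. This adds no edge to any torso, because the smaller bag was already a clique in the torso of the larger one. Afterwards there are at most $n$ bags. Once $\mathcal T$ is rooted, each bag shares at most $k$ vertices with its parent, and so $\sum_x|W_x|\le(k+1)n$.

\emph{Queries within a bag.}
Define a digraph $G_x$ on $W_x$ as follows. For every edge $uv$ of the torso, add the arcs $uv$ and $vu$ with weights $d_G(u,v)$ and $d_G(v,u)$, omitting those of infinite weight. Consider a path of $G$ between vertices of $W_x$. It splits into arcs within $W_x$ and excursions outside $W_x$, and both ends of an excursion lie in one adhesion set. Hence distances in $G_x$ equal distances in $G$.

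Store the distances between every vertex of $W_x$ and every apex of $G_x$, in both directions. Apply Lemma~\ref{lem:vortex} and Theorem~\ref{thm:model} to $G_x$ without its apices. A shortest path in $G_x$ either contains an apex or avoids all of them. So the distance between two vertices of $W_x$ is found with $O(k)$ lookups and at most one oracle query. The space over all bags is $O(m^2n^{1+1/m})$.

\emph{General queries.}
Assign to every vertex $v$ a node $\eta(v)$ with $v\in W_{\eta(v)}$. Take a centroid decomposition of $\mathcal T$, which has depth $O(\log n)$. For each ancestor $x$ of $\eta(v)$ in this decomposition, define a set $A_x(v)\subseteq W_x$. If $x=\eta(v)$, it is $\{v\}$. Otherwise it is the adhesion set of the first edge on the path from $x$ to $\eta(v)$ in $\mathcal T$. Store $d_G(v,a)$ and $d_G(a,v)$ for all $a\in A_x(v)$. This takes $O(n\log n)$ space, which is within our bound because $mn^{1/m}\ge\ln n$.

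Given $s$ and $t$, find in $O(\log n)$ time the lowest common ancestor $x$ of $\eta(s)$ and $\eta(t)$ in the centroid decomposition. It lies on the path between $\eta(s)$ and $\eta(t)$ in $\mathcal T$. So every $s\to t$ path meets $W_x$. Its first vertex in $W_x$ belongs to $A_x(s)$, and its last belongs to $A_x(t)$. Therefore
\[
d_G(s,t)=\min_{a\in A_x(s),\ a'\in A_x(t)}\bigl(d_G(s,a)+d_G(a,a')+d_G(a',t)\bigr).
\]
This requires at most $k^2$ queries within $W_x$, for a total time of $2^{O(m)}\log n$. All parts of the oracle are built in polynomial time.
\end{proof}

\paragraph*{Remarks.}
Theorem~\ref{thm:main} does not give $n\log^{O(1)}n$ space and $\log^{O(1)}n$ query time simultaneously. To our knowledge this is open even for planar digraphs. The loss is in Lemma~\ref{lem:lift}, where the number of candidates may grow by a constant factor at every level. We also do not know whether $O(n^{1+\eps})$ space allows constant query time. For fixed $m$, the binary search in the locators is the only step of Section~\ref{sec:oracle} that takes more than constant time. Finally, we prove only a polynomial bound on the construction time.

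\appendix

\section{Proof of the hierarchy lemma}\label{app:hierarchy}

The side test needs connected pieces with few children, so we first prove a separator lemma with few connected parts. It is in the spirit of the bond carvings of Seymour and Thomas~\cite{ST94}.

We use the theorem of Alon, Seymour and Thomas~\cite{AST90}. In a graph with $\nu$ nodes that excludes a fixed minor, one can find in polynomial time $O(\sqrt\nu)$ nodes whose removal leaves components with at most $2\nu/3$ nodes. This applies to all subgraphs of $M^*$. These have maximum degree three, so for $\nu\ge2$ we may remove $O(\sqrt\nu)$ edges instead.

\begin{lemma}\label{lem:cut}
Let $D$ be a connected subgraph of $M^*$ with $\nu$ nodes and nonnegative node weights. In polynomial time one can partition its nodes into at most four connected parts, with $O(\sqrt\nu)$ edges between different parts, so that each part is a single node or has at most $2/3$ of the total weight.
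\end{lemma}
\begin{proof}
We may assume that the total weight is $1$. Call a nonempty connected set $Z$ of nodes a \emph{core} if every component of $D-Z$ has weight less than $1/3$. We start with the core $Z=V(D)$ and shrink it in rounds. We mark edges along the way, so that all edges leaving $Z$ are always marked.

If $Z$ is a single node at the start of a round, output $Z$ and the at most three components of $D-Z$. Otherwise, mark $O(\sqrt{|Z|})$ edges whose removal splits $D[Z]$ into connected \emph{blocks} of at most $2|Z|/3$ nodes. Repeat the following step while $Z$ consists of at least two blocks.

Contract the blocks of $Z$, and choose two leaves $Y_1,Y_2$ of a spanning tree of the resulting graph. Then both $Z\setminus Y_1$ and $Z\setminus Y_2$ are connected. Let $A_i$ be the union of $Y_i$ and the components of $D-Z$ adjacent to $Y_i$.
\begin{itemize}
\item If some $A_i$ has weight less than $1/3$, then $Z\setminus Y_i$ is a core. Replace $Z$ by it.
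\item Otherwise $A_1\setminus A_2$ has weight at most $2/3$, and $A_1$ has weight at least $1/3$. The set $A_1\cap A_2$ is a union of components of $D-Z$, each of weight less than $1/3$. Start with $A=A_1\setminus A_2$, and add these components one at a time until $A$ has weight at least $1/3$. Its weight is then at most $2/3$.

The set $A$ is connected. Its complement is connected too, since it consists of $Z\setminus Y_1$ and components of $D-Z$ adjacent to $Z\setminus Y_1$. All edges leaving $A$ are marked. Output $A$ and its complement, and stop.
\end{itemize}
When only one block remains, start a new round. Each round shrinks $Z$ to at most $2/3$ of its size, so $O(\sqrt\nu)$ edges are marked in total. Only marked edges join different output parts.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hierarchy}]
We split a piece $P$ with at least two faces by two applications of Lemma~\ref{lem:cut}. First apply it with unit weights. Then apply it to each resulting part, with each face weighted by the number of its edges in $\bd(P)$. We obtain at most $16$ pieces $P'$, each with at most $2|P|/3$ faces. For a constant $c$, they satisfy
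\[
\max_{P'}b(P')\le\tfrac23b(P)+c\sqrt{|P|}
\qquad\text{and}\qquad
\sum_{P'}b(P')\le b(P)+c\sqrt{|P|}.
\]
Multiplying these bounds and using the AM--GM inequality gives, for a constant $c'\ge9$,
\begin{equation}\label{eq:squares}
\sum_{P'}b(P')^2\le\tfrac34b(P)^2+c'|P|.
\end{equation}
A piece consisting of one face is left unchanged. It has $b(P)=3$, so~\eqref{eq:squares} holds for it as well.

Start with the set of all faces, and split all current pieces $\kappa L$ times. Since $\kappa L\ge\log_{3/2}N$, only single faces remain at the end. Let $\sigma_j$ be the sum of $b(P)^2$ over the pieces after $j$ steps. Then $\sigma_0=0$, and $\sigma_{j+1}\le\frac34\sigma_j+c'N$ by~\eqref{eq:squares}. Hence $\sigma_j\le4c'N$ for all $j$.

Let $\cP_i$ be the partition after $\kappa(L-i)$ steps. Every piece has at most $16^\kappa=\rho$ children. Since $N\ge2$, the first step splits the root, so only $\cP_L$ has a single piece.
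\end{proof}

\end{document}
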